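\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\def\DZ{\mathbb Z}\def\DR{\mathbb R}\def\DP{\mathbb P}\def\DE{\mathbb E}\def\DQ{\mathbb Q}
\def\cE{\mathcal E}\def\cA{\mathcal A}\def\cc{\mathsf c}
\def\one{\mathbf 1}\def\eps{\varepsilon}\def\Lam{\Lambda}\def\ess{\mathrm{ess}}

\begin{document}

\title[Generic point spectrum on the square lattice]
{Spectral gaps at any energy\\ and generic pure point spectrum\\
for bounded potentials on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger operators on $\DZ^2$ with arbitrary bounded real potentials.
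We prove that any given energy can be removed from the spectrum by a perturbation of the
potential of sup-norm at most $\eps$, with a gap whose size depends only on $\eps$.
We infer that for a Baire generic potential in $\ell^\infty(\DZ^2)$ the spectrum is pure point,
the eigenfunctions decay exponentially, and the essential spectrum is a Cantor set.
This extends to two dimensions a theorem of Avila and Damanik.
The proof uses an auxiliary ensemble of perturbations for which the quantum conductance obeys
an approximate Dirichlet principle.
\end{abstract}

\maketitle

\section{Introduction. The model and the main results.}

We consider the lattice Schr\"odinger operators $H_V=\Delta+V$ in $\ell^2(\DZ^2)$,
\begin{equation}
(H_Vf)(x)=\sum_{y:\,\|y-x\|=1}f(y)+V(x)f(x),
\end{equation}
where $V$ ranges over the Banach space $\ell^\infty(\DZ^2)$ of bounded real functions.
A property is called \emph{generic} if it holds on a dense $G_\delta$ set.

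The generic spectral type depends on the topology. For the product topology, Simon \cite{Si}
found it to be singular continuous. For the norm topology on $\ell^\infty(\DZ)$, Avila and
Damanik \cite{AD} recently proved that it is pure point, with exponentially decaying
eigenfunctions and a Cantor essential spectrum of zero spectral weight. To the best of our
knowledge, the problem has remained open in every dimension greater than one.

The main difficulty is to open spectral gaps. In one dimension this can be done with transfer
matrices; see, e.g., Avila, Bochi and Damanik \cite{ABD}. In the plane, spectral bands tend to
overlap. Embree and Fillman \cite{EF} and Han and Jitomirskaya \cite{HJ} showed that a periodic
potential, small enough in terms of its period, opens at most one gap. Multi-dimensional Cantor
spectra are known for potentials with a special structure, such as the separable ones of Damanik,
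Fillman and Gorodetski \cite{DFG} and the monotone quasi-periodic ones of Kachkovskiy, Parnovski and
Shterenberg \cite{KPS}.

Among recent two-dimensional results, the closest to ours is the theorem of OpenAI \cite{OAI}:
with independent, uniformly distributed site potentials, the spectrum is almost surely pure
point at every positive disorder, as predicted in \cite{AALR}. That theorem concerns random
perturbations of $V=0$, whose spectrum is an interval. We do not use it.

\smallskip
$\blacklozenge$ In the present paper the potential to be perturbed is arbitrary. No periodicity,
ergodicity or symmetry is assumed, and the perturbation is as weak as one likes.

$\blacklozenge$ The perturbation has to be small at \emph{every} site, and resonances have to be
excluded \emph{everywhere}. Probability serves only to select one such perturbation. An auxiliary
probability space of parameters plays this role, at strong disorder, in Chulaevsky's
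work \cite{Ch}.

\subsection{Elimination of absorbers: An informal discussion}

The complex perturbation $-i\eta$ makes $H_V-E$ invertible. We turn it into a real one by random
steps which preserve the mean of every bounded holomorphic function of the potential. The basic
example, due to Lloyd \cite{Ll}, replaces $-i\eta$ by a Cauchy variable.

The absorbing sites act as the terminals of a resistor network, like the voltage probes of
B\"uttiker \cite{Bu}. The Hamiltonian is a symmetric matrix, and for this reason a step of
\emph{rank one} does not increase the mean Dirichlet energy of the network. However, steps made at
single sites produce large values of the potential. Steps made on large boxes keep the potential
small, but have large rank.

We resolve this conflict in two stages. A small bounded noise first reduces the number of channels
leaving a large box to $O(1)$ (Sect.~\ref{s:initial}). The sites of the box then fall into
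boundedly many groups, such that all sites of one group emit almost the same wave. A step made on a
whole group is both very small and almost of rank one (Sect.~\ref{s:nodes}).

In the plane, the Dirichlet energy is scale invariant. We show that a ring of any size is almost
insulating with a probability bounded from below (Sect.~\ref{s:rings}). Each scale thus removes a
fixed fraction of the energy (Sect.~\ref{s:induction}). This gives exponential decay of the Green
functions, and the Lov\'asz Local Lemma selects a perturbation without resonances
(Sect.~\ref{s:gap}).

\subsection{Main results}

\begin{theorem}\label{t:gap}
For every $\eps>0$ there is $\delta_\eps>0$ with the following property. For any
$V\in\ell^\infty(\DZ^2)$ and any $E\in\DR$ there is a real potential $W$ with
$\|W\|_\infty\le\eps$ and
$$
\sigma(H_{V+W})\cap(E-\delta_\eps,E+\delta_\eps)=\varnothing .
$$
\end{theorem}

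\begin{theorem}\label{t:generic}
For a generic $V\in\ell^\infty(\DZ^2)$:
\begin{enumerate}[\rm(A)]
\item $\sigma(H_V)$ is nowhere dense, and $\sigma_\ess(H_V)$ is a Cantor set;
\item every spectral measure of $H_V$ gives zero weight to $\sigma_\ess(H_V)$;
\item $H_V$ has pure point spectrum, its eigenvalues are isolated and of finite multiplicity,
and its eigenfunctions decay exponentially.
\end{enumerate}
\end{theorem}

Theorem \ref{t:gap} is proved in Sect.~\ref{s:gap} and Theorem \ref{t:generic} in
Sect.~\ref{s:generic}. We make no claim about dimensions greater than two.

\section{Absorbing potentials and conductances}

\subsection{Conventions and the order of the parameters}

Until the end of Sect.~\ref{s:gap} we fix $\eps\in(0,1)$ and take $E=0$, which is no loss of
generality. Partition $\DZ^2$ into $R\times R$ squares, called \emph{boxes}, and set
$$
\eta=8/R .
$$
Distances between boxes are measured in the max-norm on the lattice of boxes. A \emph{layer} is
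the set of boxes at a given distance from a square made of boxes.

The constants $C,c>0$ and those implied by $\lesssim$ may depend on $\eps$. They never depend on
$V$, on $R\ge R_0(\eps)$, on positions in the lattice, or on the parameter $\kappa$ of
Sect.~\ref{s:nodes}. ``Tight'' means bounded in probability with the same uniformity.
The parameters will be fixed in this order: a length $L$ (in boxes), an accuracy $\delta$, the
step size $\kappa$, and finally $R$.

We write $s_j(\cdot)$ for singular values, $\|\cdot\|_p$ for Schatten norms and $\|\cdot\|$ for
the operator norm.

\subsection{Scattering matrices and moves}

Let $\Lam\subset\DZ^2$ be finite and let $Z$ be a complex potential with $D:=-\Im Z\ge0$.
For $H=\Delta_\Lam+Z$ with Dirichlet boundary conditions, put
$$
G=H^{-1},\qquad S=1+2iD^{1/2}GD^{1/2}.
$$
The matrix $S$ is symmetric. It is unitary because $G-G^*=2iG^*DG$. In particular,
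\begin{equation}\label{e:DGD}
\|D^{1/2}GD^{1/2}\|\le1 .
\end{equation}
The \emph{conductance} between disjoint sets $X,Y$ is
$\cc(X,Y)=\|S_{YX}\|_2^2=\cc(Y,X)$. Sites with $D=0$ do not contribute to it.

\begin{definition}
A \emph{disc move} replaces $Z$ by $Z+\zeta w$, where $|w|\le D/2$ and $\zeta$ is uniform on the
unit circle. A \emph{Cauchy move} on $X$ replaces $Z$ by $\Re Z+\vartheta D$ on $X$, where
$\vartheta$ is a single standard Cauchy variable. The function $w$ or the set $X$ may depend on
the past, of which $\zeta$ and $\vartheta$ are independent.
\end{definition}

All sequences of moves have bounded length. Outside Sect.~\ref{ss:ohm} they start from
$D\equiv\eta$, so $H$ is almost surely invertible: in each move, $\det H$ is a nonzero polynomial
in $\zeta$ or $\vartheta$. The martingales below are Hardy martingales in the sense of \cite{Ga}.

\begin{lemma}\label{l:mart}
{\rm(a)} The entries $S_{xy}$ with $x,y$ outside the supports of the moves are martingales.
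Under moves supported outside $X\cup Y$, $\cc(X,Y)^s$ is a submartingale for every $s>0$.

{\rm(b)} Under moves supported in $Y$, $\cc(X,Y)$ is a supermartingale, and
$$
\DE\sup_t\|(S_t-S_0)_{Y^cX}\|_2^2\le4\cc_0(X,Y).
$$
\end{lemma}

\begin{proof}
These entries are bounded holomorphic functions of $\zeta$ in the disc, or of $\vartheta$ in the
lower half-plane. The old potential corresponds to $\zeta=0$ or $\vartheta=-i$. The mean value
property and subharmonicity give (a). By unitarity, $\cc(X,Y)=|X|-\|S_{Y^cX}\|_2^2$. So (b) follows
from the martingale property alone, by orthogonality of increments and Doob's inequality.
\end{proof}

\subsection{Screening and resonances}

\begin{lemma}\label{l:screen}
Let $D=\eta$ on a layer $X$. Let $P$ lie on one side of $X$, and let $Y$ be the other side.
Let $H'$ coincide with $H$ outside $Y$; in $Y$, both the potential and the domain may differ.
There is a function $0\le\chi\le1$, equal to $0$ on $Y$ and to $1$ on the side containing $P$,
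such that
\begin{equation}\label{e:screen}
\|S\one_P-\chi S'\one_P\|_2^2\le\cc'(P,X).
\end{equation}
Hence $\cc(P,F)\le4\cc'(P,F\setminus Y)$ for any $F\supset X$ disjoint from $P$. Moreover,
\begin{equation}\label{e:factor}
S_{YP}=\tfrac i2S_{YX}KS_{XP},\qquad K=\eta^{-1}[\Delta,\chi],\quad\|K\|\le1,
\end{equation}
so that $\cc(P,Y)\le\min\{\cc(P,X),\cc(X,Y)\}$.
\end{lemma}

\begin{proof}
Let $\chi$ be $2/R$-Lipschitz and vary only on bonds inside $X$. For $\psi'=G'D^{1/2}\one_P$ we
have $H\chi\psi'=D^{1/2}\one_P+[\Delta,\chi]\psi'$. Therefore
$S\one_P=\chi S'\one_P-D^{1/2}GD^{1/2}KS'_{XP}$. Now use \eqref{e:DGD}; for \eqref{e:factor},
take $H'=H$.
\end{proof}

Next, let $Z^0$ have $D=\eta$ on a set $X$, and let $Z$ be obtained from it by moves supported in
$X$. On $X$ put $\Theta=(Z-Z^0)/(Z-Z^0-2i\eta)$ and $r=S^0_{XX}$. Both are contractions, and
$1+G^0_{XX}(Z-Z^0)=(1-r\Theta)(1-\Theta)^{-1}$. The resolvent identity gives
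\begin{align}
S_{X^cX^c}&=S^0_{X^cX^c}+S^0_{X^cX}\,\Theta(1-r\Theta)^{-1}S^0_{XX^c},\label{e:res1}\\
\one_XG&=(1-\Theta)(1-r\Theta)^{-1}\one_XG^0.\label{e:res2}
\end{align}
The following lemma is a variant of the weak-$L^1$ bounds for dissipative operators used in
\cite{AENSS}.

\begin{lemma}\label{l:weak}
Let $T$ be $\Theta(1-r\Theta)^{-1}$ or $(1-\Theta)(1-r\Theta)^{-1}$. For matrices $a,b$ fixed
before the moves, $u>0$ and $0<p\le1$,
\begin{align}
\DP\{\|bTa\|_2>u\}&\lesssim u^{-1}\|a\|_2\|b\|_2,\label{e:weak}\\
\DE\,\#\{j:s_j(bTa)>u\}&\le C_p\,u^{-p}\big(\|a\|_{2p}^{2p}+\|b\|_{2p}^{2p}\big).\label{e:count}
\end{align}
\end{lemma}

\begin{proof}
The matrices $(1-r\Theta)^{-1}$ and $\Theta(1-r\Theta)^{-1}$ are blocks of
$$
\mathcal R=\begin{pmatrix}1&-r\\-\Theta&1\end{pmatrix}^{-1},
$$
so it suffices to treat $b\mathcal Ra$. We have $\Re\mathcal R\ge0$, and $\|\mathcal R\|\le2$
initially. Put $e=(a,b^*)$ and $F=e^*\mathcal Re/u$, so that $b\mathcal Ra/u$ is a block of $F$.
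Since $\Re F\ge0$,
$$
|\det(1+F)|^2\ge\det(1+F^*F)\ge1 .
$$
Thus $1/\det(1+F)$ is a bounded holomorphic function along each move, and Jensen's inequality gives
$$
\DE\sum_j\log(1+s_j(F)^2)\le2\log|\det(1+F_0)|\le C_p\,u^{-p}\|e\|_{2p}^{2p},
$$
where $F_0$ is the initial value of $F$. This proves \eqref{e:count}. The sum on the left is at
least $\log(1+\|F\|_2^2)$. To get \eqref{e:weak}, take $p=1$ and rescale $a,b$ so that
$\|a\|_2=\|b\|_2$.
\end{proof}

\section{Conductance bounds: initial scale}\label{s:initial}

\subsection{An Ohm-type bound for bounded noise}\label{ss:ohm}

\begin{prop}\label{p:ohm}
Let $\eps'\in(0,1)$, and let $\cA=Q'\setminus Q$ be a square annulus of thickness
$R\ge R_0(\eps')$ and side at most $100R$. There is a random real potential $\omega$, supported in
$\cA$ and with $|\omega|\le\eps'$, with the following property. For any $\Lam$ containing $Q'$ and
its neighbors, and any nonrandom $Z$ with $\Im Z\le0$, the potential $Z+\omega$ satisfies
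$$
\DE\,\cc(Q,\Lam\setminus Q')\le C(\eps'),
$$
provided that the conductance is almost surely defined.
\end{prop}

\begin{proof}
By Fatou's lemma we may assume $D>0$ outside $\cA$. Then $H$ is always invertible. Indeed, a null
vector is supported in $\cA$, and the equation fails just to the right of a rightmost point of its
support. By Lemma \ref{l:mart}(a), applied to a Cauchy move on $\cA$, we may also assume that $Z$
is real on $\cA$.

\smallskip\noindent\textbf{1. The noise.}
Let $y>0$ be small, $\lambda=y^2$ and $\ell=\lceil y^{-2}\rceil$. In Steps 1--3 the constants do
not depend on $y$. Going outwards, cut $\cA$ into shells $X_1,\dots,X_n$ of thickness $\ell$, with
$n=\lfloor R/\ell\rfloor$. For $x\in X_j$ put $\omega(x)=z_j+\lambda\xi_x$, where all variables are
independent. The $\xi_x$ have density $\cos^2(\pi\xi/2)$ on $[-1,1]$. The $z_j$ have density
proportional to $\beta(z)y/(z^2+y^2)$, where $\beta$ is a fixed smooth cutoff with values in
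$[0,1]$, supported in $[-\eps'/2,\eps'/2]$ and equal to $1$ near $0$.

Let $F$ be holomorphic in the lower half-plane and continuous up to $\DR$, with
$|F(z)|\le m|\Im z|^{-2}$ for $|z|\le1$. Then
\begin{equation}\label{e:stokes}
\DE F(z_j)=c_y\big(F(-iy)+O(ym)\big),\qquad 1\le c_y\le2 .
\end{equation}
To see this, extend $\beta$ to a function $\tilde\beta$ supported in the unit disc and equal to $1$
near $0$, with $|\bar\partial\tilde\beta|\le C|\Im z|^2$, and apply Stokes' formula. The pole at
$-iy$ gives the main term, while $|y/(z^2+y^2)|\le Cy$ on the support of
$\bar\partial\tilde\beta$.

Let $r=S_{QQ}$, and let $r_j$ be its conditional mean given the variables of $X_1,\dots,X_j$. Put
$\Phi_j=\Tr(1-r_j^*r_j)\ge0$. Then $\Phi_n=\cc(Q,\Lam\setminus Q')$.

\smallskip\noindent\textbf{2. Comparison with an absorber.}
Fix $j$ and condition on the earlier shells. Write $X=X_j$, and let $O$ be the union of $X$ and its
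exterior. Let $H^\circ$ have potential $\Re Z-iy$ on $O$ and coincide with $H$ elsewhere. Put
$$
\psi=GD^{1/2}\one_Q,\qquad\psi^\circ=G^\circ D^{1/2}\one_Q,\qquad a=\|\one_O\psi^\circ\|_2^2 .
$$
By unitarity, $\Tr(1-r^{\circ*}r^\circ)=4ya$.

Let $\chi$ decrease from $1$ to $0$ across $X$, with $\|[\Delta,\chi]\|\le8/\ell$. Since
$H^\circ(1-\chi)\psi^\circ=-[\Delta,\chi]\psi^\circ$, we have
$\|(1-\chi)\psi^\circ\|_2\le Cy\sqrt a$. Now give $z_j$ a complex value $z$ with $\Im z<0$ and
$|z|\le1$. Whatever the remaining variables are,
$$
\psi=\chi\psi^\circ-Gf,\qquad r-r^\circ=-2i\psi^Tf,\qquad
f=[\Delta,\chi]\psi^\circ+(z+iy+\lambda\xi)\one_X\chi\psi^\circ .
$$
Here $f$ is supported in $X$, and $\|\one_XG\one_X\|\le|\Im z|^{-1}$ by \eqref{e:DGD}. Hence
\begin{gather}
\|\one_X\psi\|_2\le C\sqrt a/|\Im z|,\qquad\|r-r^\circ\|_1\le Ca/|\Im z|,\label{e:ohm1}\\
\|\one_X\psi-\one_O\psi^\circ\|_2\le Cy\sqrt a\quad\text{for }z=-iy.\label{e:ohm2}
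\end{gather}
Apply \eqref{e:stokes} to $\Tr b(r-r^\circ)$ with $\|b\|\le1$. We obtain
$\|r_{j-1}-r^\circ\|_1\le Ca/y$, and so
\begin{equation}\label{e:ohm3}
\Phi_{j-1}\le Ca/y .
\end{equation}

\smallskip\noindent\textbf{3. Backscattering.}
Let $\psi(x)$ denote the $x$-th row of $\psi$. As $G$ is symmetric,
$\partial r/\partial\xi_x=-2i\lambda\psi(x)^T\psi(x)$. Choose unit row vectors $e_x$ with
$\psi^\circ(x)=|\psi^\circ(x)|e_x$, and put $b_x=e_x^*\bar e_x$ and
$\varsigma_x=\pi\tan(\pi\xi_x/2)$. Then $\DE\varsigma_x=0$ and $\DE\varsigma_x^2=\pi^2$.
Average over all remaining variables except $z_j=z$ and integrate by parts:
$$
F(z):=\DE\sum_{x\in X}\varsigma_x\Tr(b_xr)=-2i\lambda\,\DE\sum_{x\in X}(\psi(x)e_x^*)^2 .
$$
By \eqref{e:ohm1}, we can use \eqref{e:stokes} with $m=C\lambda a$. By \eqref{e:ohm2},
$F(-iy)=-2i\lambda a(1+O(y))$. Fix $y$ so small that $|\DE F(z_j)|\ge\lambda a$. The
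Cauchy--Schwarz inequality yields
$$
\lambda^2a^2\le\Big|\DE\sum_{x\in X}\varsigma_x\Tr b_x(r_j-r_{j-1})\Big|^2
\le\pi^2|X|\,\DE\|r_j-r_{j-1}\|_2^2=\pi^2|X|\,(\Phi_{j-1}-\DE\Phi_j).
$$

\smallskip\noindent\textbf{4. Conclusion.}
Remove the conditioning and put $u_j=\DE\Phi_j$. Since $|X|\le400R\ell$, the last bound and
\eqref{e:ohm3} give $u_j\le u_{j-1}-cu_{j-1}^2/R$. Thus $1/u_j\ge1/u_{j-1}+c/R$, and
$u_n\le R/(cn)\le C(\eps')$.
\end{proof}

\subsection{The network of nodes}

Let $X_n(B)$ be the layer at distance $n$ from a box $B$. For every $B$ and $1\le n\le17$, let
$\omega_{B,n}$ be the noise of Proposition \ref{p:ohm} on $X_n(B)$, with
$\eps'=\eps/(2\cdot35^2)$. Take these noises independent, and set
$$
V'=V+\sum_{B,n}\omega_{B,n},\qquad\text{so that }\|V'-V\|_\infty\le\eps/2 .
$$
Give the boxes independent uniform labels. A box is a \emph{node} if its label is the largest one
within distance $40$, and is \emph{ordinary} otherwise. A box is a node with probability
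$\theta=81^{-2}$, and distinct nodes are at distance greater than $40$.

A box is \emph{open} if its potential is $V'-i\eta$. An ordinary box is \emph{closed} by a Cauchy
move, which gives it the potential $V'+\eta\vartheta_B$. A region is \emph{fresh} if its ordinary
boxes are closed and its nodes are open. From now on $\Lam$ is a union of boxes, and all moves are
made after $V'$ and the labels have been drawn.

In the next lemma, the potential outside the indicated ball or annulus is any potential obtained
from open boxes by moves, made after the ball or annulus has been drawn.

\begin{lemma}\label{l:local}
{\rm(a)} Let $\Lam$ contain $B$, $X_1(B)$ and $X_2(B)$. Suppose that the ball of radius $n\ge1$
about $B$ is fresh, except for a nonrandom set of boxes which are kept open. Then
$$
\DE\,\cc(B,\{B':\dist(B,B')>n\})\lesssim e^{-cn}.
$$

{\rm(b)} Suppose that this ball is fresh and that $\Lam$ contains the ball of radius $n+1$. Let
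$\cc^{(n)}(B,B')$ be computed in the latter ball alone, with $X_{n+1}(B)$ open. Then
$$
\sum_{0<\dist(B,B')\le n}\DE\sup_t|\cc_t(B,B')-\cc^{(n)}(B,B')|\lesssim e^{-cn},
$$
where $t$ runs over the moves made outside the ball of radius $n$.

{\rm(c)} Let a square annulus of side $\rho$ and width $w$ (in boxes) be fresh, and let $\Lam$
contain its $3$-neighborhood. The mean conductance between its interior and its exterior is
$\lesssim\rho e^{-cw}$.
\end{lemma}

\begin{proof}
(a) We may assume that $B$ is kept open. By Lemma \ref{l:mart}(b), we may assume that all boxes
outside the ball are open. By Lemma \ref{l:mart}(a), we may close all boxes of the ball except $B$
and the nodes on the layers $X_{100i}(B)$, $i\ge1$. The node sets of these layers are independent.

Process the layers one at a time. Let $\Phi_m$ be the conductance between $B$ and the boxes at
distance greater than $m$, while all of those are still open. Proposition \ref{p:ohm} gives
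$\DE\Phi_1\lesssim1$, and Lemma \ref{l:mart}(b) gives $\DE\Phi_m\le\DE\Phi_{m-1}$.
Let $m=100i$. Before this layer is processed, $\cc(B,X_m(B))\ge\Phi_{m-1}/2$ by
Lemma \ref{l:screen}. On average, a fraction $\theta$ of this goes to the nodes of the layer. Apply
Lemma \ref{l:mart}(b) with $Y$ consisting of the ordinary boxes of the layer and everything beyond
it. We get $\DE\Phi_m\le(1-\theta/2)\DE\Phi_{m-1}$, which proves (a).

(b) Compare both matrices with the one in which all boxes of $\Lam$ outside the ball are open. By
Lemma \ref{l:mart}(b), Lemma \ref{l:screen} and (a), the blocks $S_{B'B}$ differ by $O(e^{-cn})$ in
mean square, with the supremum over $t$ included. By (a) with $n=1$, these blocks are bounded in
mean square; note that they vanish unless $B$ and $B'$ are both nodes. Now use Cauchy--Schwarz.

(c) By Lemma \ref{l:mart}(b), we may assume that the interior and the exterior are open. By
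Lemma \ref{l:screen}, we may replace the interior by its outermost layer. Apply (a) to each box of
that layer.
\end{proof}

For a Hermitian matrix $h$ on $\ell^2(\Lam)$, define the \emph{energy}
\begin{equation}\label{e:energy}
\cE(h)=\|hS-Sh^T\|_2^2=2\Tr h^2-2\Tr(hSh^TS^*).
\end{equation}
A \emph{test function} is a function with values in $[0,1]$ which is constant on each box. For test
functions,
$$
\cE(h)=\sum_{B\ne B'}\cc(B,B')(h_B-h_{B'})^2 .
$$
Suppose that $h$ passes linearly from $1$ to $0$ across a square annulus whose side and width are
comparable to $\rho$, and that a $c\rho$-neighborhood of the annulus is fresh. Then
Lemma \ref{l:local}(a,c) gives the scale invariant bound
\begin{equation}\label{e:E0}
\DE\,\cE(h)\lesssim1 .
\end{equation}

\section{Elimination of the nodes and the Dirichlet principle}\label{s:nodes}

\subsection{The channels of a node}

Let $B$ be a node. Its \emph{reference operator} lives on the ball of radius $16$ about $B$. The
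layers $X_1(B),\dots,X_{15}(B)$ are closed, and $X=X_{16}(B)$ is open. For this operator, put
$$
r=S_{XX},\qquad\Psi(x)=S_{Xx}\ \ (x\in B),\qquad A=1-rr^*=\sum_{x\in B}\Psi(x)\Psi(x)^* .
$$
Let $A_0$ be the value of $A$ when $B$ is open, and let $v_1,v_2,\dots$ be its eigenvectors, in
decreasing order of the eigenvalues. Define $\Gamma v_j=j^{-1}v_j$, so that $\|\Gamma\|_2\le2$.

\begin{lemma}\label{l:channels}
$\Tr(\Gamma^{-4}A_0)$ is tight.
\end{lemma}

\begin{proof}
Let $(p_0,p_1,p_2,p_3)=(2,\frac{11}{10},\frac35,\frac13)$. Take $2^{k+1}-1$ consecutive closed
layers among the first $15$, with any potential elsewhere which is independent of their noises
$\omega_{B,n}$ and their Cauchy variables. We claim that the block $t$ of $S$ between their
interior and their exterior satisfies $\DE\|t\|_{p_k}^{p_k}\lesssim1$.

For $k=0$ this is Proposition \ref{p:ohm}. To pass from $k$ to $k+1$, open the middle layer and
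close it last. By \eqref{e:factor} and \eqref{e:res1}, $t=b(\frac i2K+T)a$, where $a$ and $b$ obey
the bound with exponent $p_k$. Apply \eqref{e:count} with $p=p_k/2$, and H\"older's inequality to
$bKa$. This gives $\DE\#\{j:s_j(t)>u\}\lesssim u^{-p_k/2}$. Since $\|t\|\le1$ and $p_{k+1}>p_k/2$,
integration in $u$ proves the claim.

For $k=3$ we conclude that the $j$-th eigenvalue of $A_0$ is at most a tight multiple of $j^{-6}$.
\end{proof}

\subsection{Moves of almost rank one}

Let $\kappa>0$ be small and $m=\lceil\kappa^{-2}\rceil$. Fix a $\kappa/2$-net, with at most
$J=J(\kappa)$ points, in the unit sphere of the span of $\{v_j:j\le m\}$. Put
$u(x)=\Gamma^{-1}\Psi(x)$. The vectors $u(x)$ change with the potential in $B$, while $\Gamma$ stays
fixed. For $e$ in the net, define a group of sites and its weight:
$$
g_e=\big\{x\in B:\ \big|u(x)-|u(x)|e\big|\le\kappa|u(x)|\big\},\qquad w_e=\sum_{x\in g_e}|u(x)|^2 .
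$$

\begin{definition}
A \emph{step} takes the first $e$ with $w_e\ge\kappa/J$ and makes the disc move
$Z\mapsto Z+\kappa\zeta D\one_{g_e}$. We put $\alpha=i\kappa\zeta w_e/2$. If there is no such $e$,
nothing is done and $\alpha=0$. The node is \emph{spent} after
$n_\kappa=\lceil J^2\kappa^{-5}\rceil$ steps.
\end{definition}

The steps are determined by the reference operator and the node's own variables $\zeta$. Thus,
given $V'$, the labels and the $\vartheta_B$, different nodes evolve independently, and the order in
which they are spent does not affect the result. On a spent node,
\begin{equation}\label{e:size}
|Z-V'|\le(1+\kappa)^{n_\kappa}\eta .
\end{equation}

We write $d$ for the increment in one step. By the resolvent expansion and \eqref{e:DGD}, in any
domain containing $B$,
\begin{equation}\label{e:dS}
dS_{B^cB^c}=\tfrac i2\kappa\zeta\,S_{B^cg_e}\,(1+O(\kappa))\,S_{g_eB^c},
\end{equation}
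where $O(\kappa)$ refers to the operator norm.

\begin{lemma}\label{l:spent}
The sum of $|\alpha|^2$ over the steps of a node is tight. For a spent node,
$\sum_x|u(x)|^2\to0$ in probability as $\kappa\to0$, uniformly in $V$ and $R$.
\end{lemma}

\begin{proof}
Put $F=\Gamma^{-1}dr\,(\Gamma^T)^{-1}=\sum F_{jk}v_jv_k^T$. By \eqref{e:dS},
$F=\alpha(ee^T+O(\kappa))$ in trace norm. Since $F_{jk}=F_{kj}$,
$$
\|\Gamma^{-2}dr\|_2^2=\sum_{j,k}|F_{jk}|^2j^2k^{-2}\ge\|F\|_2^2\ge|\alpha|^2/2 .
$$
The matrix $r$ is a martingale. Hence
$\Tr(\Gamma^{-4}A)=\Tr\Gamma^{-4}-\|\Gamma^{-2}r\|_2^2$ is a nonnegative supermartingale, and the
conditional mean of $\sum|\alpha|^2$ is at most $2\Tr(\Gamma^{-4}A_0)$. Lemma \ref{l:channels}
gives the first claim.

If all steps are nontrivial, then $\sum|\alpha|^2\ge1/(4\kappa)$. So, with probability tending to
$1$, we end with $w_e<\kappa/J$ for all $e$. If $x$ belongs to no group, the component of $u(x)$
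orthogonal to $v_1,\dots,v_m$ has norm at least $\kappa|u(x)|/4$. Therefore
$$
\sum_x|u(x)|^2\le\kappa+16\kappa^{-2}m^{-2}\Tr(\Gamma^{-4}A),
$$
which tends to $0$ in probability.
\end{proof}

\subsection{The Dirichlet principle}

Fix $\Lam$ and a nonrandom set of boxes to be kept open, and close the other ordinary boxes. A node
is \emph{admissible} if its distance from that set and from $\Lam^c$ exceeds $20$. A \emph{run}
starts with some admissible nodes spent and all other nodes open, and spends further admissible
nodes one after another. We specify runs by lists of boxes, ignoring those which are not nodes.
The number of runs is then bounded in terms of the number of boxes in $\Lam$.

\begin{prop}\label{p:dirichlet}
Let $\delta\in(0,1)$, and let $\kappa$ be small in terms of $\delta$ and the number of boxes in
$\Lam$. Each run has a stopping time, called the \emph{alarm}. The probability that the alarm sounds
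in at least one run is at most $\delta$. A run stopped at its alarm has the following properties.
\begin{enumerate}[\rm(a)]
\item Before the alarm, at the start and each time a node has been spent,
$\sum_{B\,\mathrm{spent}}\cc(B,B^c)\le\delta$.
\item Let $h$ be Hermitian with $\|h\|\le2$, and suppose that $h\one_B=h_B\one_B$, $h_B\in\DR$, for
each node $B$ of the run. Then
$$
\cE_t(h)=\cE_0(h)+\mathcal N_t-2q_t(h)+O(\delta),\qquad
q_t(h)=\sum_{\mathrm{steps}}|\alpha|^2\big(f^*(h-h_B)f\big)^2 .
$$
Here $\mathcal N$ is a martingale starting at $0$, $B$ is the node being moved, and the vectors $f$
do not depend on $h$. The term $O(\delta)$ bounds the sum of the absolute errors of all steps.
\item If $v$ is a unit vector vanishing on the nodes of the run, then
$\sum|d(v^*S\bar v)|^2=q(vv^*)+O(\delta)$.
\item For a test function $h$, conditionally on the start of the run,
$$
\DE\sup_t\big(\cE_t(h)+q_t(h)\big)^2\lesssim(1+\cE_0(h))^2 .
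$$
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1. From the reference operator to the true one.}
Fix an admissible node $B$ and the set of other nodes which are spent. Let $\chi$ and $K$ be as in
Lemma \ref{l:screen}, for the layer $X_{16}(B)$. On a box $b$ of this layer, the true potential
exceeds the reference potential by $\eta(\vartheta_b+i)$. The computation in that lemma therefore
gives, for $x\in B$,
$$
S_{B^cx}=M\Gamma u(x),\qquad
M=-\one_{B^c}D^{1/2}G\eta^{1/2}\Big(K+\sum_{b\subset X_{16}(B)}(\vartheta_b+i)\chi\one_b\Big).
$$

We claim that the maximum of $\|M\Gamma\|$ over the evolution of $B$ is tight. Start from the state
$Z^0$ in which $X'=B\cup X_{16}(B)$ is open, close $X_{16}(B)$, and then spend $B$. Neither
$\Gamma$ nor the other nodes depend on the variables $\vartheta_b$ of this layer. The other nodes do
not depend on $\omega_{B,17}$ either, so $\DE\|S^0_{X'^cX'}\|_2^2\lesssim1$ by
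Proposition \ref{p:ohm}. By the transpose of \eqref{e:res2}, $M\Gamma$ is a linear combination,
with tight coefficients, of boundedly many terms $S^0_{X'^cX'}T^Ta$, where $a$ is fixed and
$\|a\|_2\le2$. Apply \eqref{e:weak} to each term, stopping the moves when its norm first exceeds
$u$. The claim follows.

\smallskip\noindent\textbf{2. The alarm.}
Let the alarm sound before any step at which $\|M\Gamma\|$, or the sum of $|\alpha|^2$ including
that step, exceeds a number $K_0\ge1$. Both quantities are known before the step. Let it also sound
when the bound in (a) fails. We have $\cc(B,B^c)\le\|M\Gamma\|^2\sum_x|u(x)|^2$. By Step 1 and
Lemma \ref{l:spent}, the total probability of an alarm is at most $\delta$ if we first take $K_0$
large and then $\kappa$ small. We also require $\kappa K_0^5\le\delta$.

\smallskip\noindent\textbf{3. One step.}
By \eqref{e:dS}, in trace norm,
$$
dS_{B^cB^c}=\alpha\big(ff^T+O(\kappa K_0^2)\big),\qquad f=M\Gamma e,\quad|f|\le K_0 .
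$$
This gives (c). Put $\tilde h=h-h_B$. Then $\cE(h)=\cE(\tilde h)$, and since $\tilde h$ vanishes on
$B$, formula \eqref{e:energy} involves only $S_{B^cB^c}$. Hence
$$
d\cE(h)=-4\Re\Tr(\tilde h\,dS\,\tilde h^TS^*)-2\Tr(\tilde h\,dS\,\tilde h^TdS^*).
$$
The first term is a martingale increment $d\mathcal N$. The last trace equals
$|\alpha|^2\big((f^*\tilde hf)^2+O(\kappa K_0^4)\big)$. This proves (b).

For (d), observe that
$$
|d\mathcal N|\le4\|\tilde h\,dS\,\tilde h^T\|_1\lesssim|\alpha|(f^*\tilde h^2f+\kappa K_0^2),
\qquad\tilde h^2=(h^2-h_B^2)-2h_B\tilde h .
$$
Thus $\sum|d\mathcal N|^2\lesssim q(h^2)+q(h)+\delta$. By (b) and the bound $\cE(h^2)\le4\cE(h)$,
the mean of this sum is $\lesssim1+\cE_0(h)$. Doob's inequality and (b) complete the proof.
\end{proof}

\section{Insulating rings: arbitrary scale}\label{s:rings}

Let $|B|$ denote the distance of $B$ from a fixed box. The \emph{ring of scale $\rho$} is the
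following configuration on $\Lam=\{0.55\rho\le|B|\le1.45\rho\}$. The boxes with $|B|\le0.6\rho$ or
$|B|\ge1.4\rho$ are kept open, and the other ordinary boxes are closed. The nodes with
$0.7\rho\le|B|\le1.3\rho$ are spent, and the other nodes are open. Put
$$
P=\{|B|<0.7\rho\},\qquad\Phi=\cc(P,P^c).
$$

\begin{prop}\label{p:ring}
For each $\tau>0$ there are $p>0$ and $\rho_*$ such that $\DP\{\Phi\le\tau\}\ge p$ whenever
$\rho\ge\rho_*$ and $\kappa\le\kappa_*(\tau,\rho)$.
\end{prop}

$\blacklozenge$ The point is that $p$ depends neither on $\rho$ nor on $\kappa$.

\begin{proof}
We construct a law $\DQ$ with $d\DQ/d\DP\le2^{CN^2}$ and $\DQ\{\Phi\le\tau\}\ge1/2$, where
$N=N(\tau)$. Only the law of the variables $\zeta$ is changed, and entries of $S$ away from the
moved nodes remain martingales. So Lemma \ref{l:mart}(b) and Lemma \ref{l:local} remain valid.
We write $o(1)$ for quantities which, at fixed $N$, tend to $0$ in probability when $\rho$ is large
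and $\delta,\kappa$ are then taken small. Alarms have probability $o(1)$ under both laws.

In this proof $r=S_{PP}$ and $A=1-r^*r$, so that $\cc(P,P^c)=\Tr A$. For a fixed projection $\Pi$,
$\Tr(\Pi A)$ is a nonnegative supermartingale.

\smallskip\noindent\textbf{1. Reduction to finitely many channels.}
Under $\DP$, spend the nodes with $|B|/\rho\in[0.7,0.8]\cup[0.9,1]$. Let $X$ be the union of the
nodes between these zones, and let $Y=\{|B|>\rho\}$. By \eqref{e:E0} and
Proposition \ref{p:dirichlet}(b), $\cc(P,X)$ and $\cc(X,Y)$ are tight. By Lemma \ref{l:local}(c),
$\cc(P,Y)=o(1)$.

Now spend the nodes of $X$. By \eqref{e:res1}, and by \eqref{e:count} with exponent $1$, $S_{YP}$ is
the sum of a matrix with tight norm $\|\cdot\|_{3/2}$ and a matrix with $\|\cdot\|_2=o(1)$. The
spent nodes contribute $o(1)$ to $\Tr A$. Hence $\Tr A$ is tight. Moreover, there is a projection
$\Pi$ of rank at most $m=m(\tau)$ such that $\Tr((1-\Pi)A)\le\tau/1000$ with probability at least
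$0.99$. By the maximal inequality,
\begin{equation}\label{e:tail}
\Tr A\le m\|A\|+\tau/8\quad\text{at all later times}
\end{equation}
with $\DQ$-probability at least $0.98$.

\smallskip\noindent\textbf{2. The stages.}
Put $s=\rho/(200N)$ and $\rho_t=\rho+50ts$ for $1\le t\le N$. Place $O(N)$ points $z_i$ along the
contour $|B|=\rho_t$, at spacing $s$. Split them into boundedly many classes, so that points of one
class are more than $15s$ apart. Stage $t$ has three parts:
\begin{enumerate}[(i)]
\item spend all remaining nodes with $\rho<|B|\le\rho_t$, under $\DP$;
\item for one class, spend the \emph{blocks} of remaining nodes within distance $7s$ of its points
$z_i$, under a modified law;
\item spend the remaining nodes with $\rho<|B|\le\rho_t+10s$, under $\DP$.
\end{enumerate}
After stage $N$, the rest of the ring is completed under $\DP$.

For each $i$, consider three test functions. They pass linearly from $1$ to $0$ as the distance from
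$z_i$ runs over $[2s,3s]$, $[4s,5s]$ and $[6s,7s]$, respectively. At the start of the stage, the
$s$-neighborhoods of their supports are fresh. By Lemma \ref{l:local}(a,b) with
$n=\lfloor\sqrt s\rfloor$, their energies then differ by $o(1)$ from three independent variables of
bounded mean, built from the $\cc^{(n)}$. Let $\varphi_i$ be the function for which that variable is
smallest. The minimum has tail $O(u^{-3})$, hence a bounded second moment.

Let $E_i=1+\cE(\varphi_i)$ after part (i). By Proposition \ref{p:dirichlet}(d),
\begin{equation}\label{e:Ei}
\DE_\DQ\,[E_i^2\one_{\mathcal G}]\lesssim1
\end{equation}
for all $i$ and all stages, where $\mathcal G$ is an event of probability $1-o(1)$.

In Steps 3 and 4 we condition on the state after part (i). Choose a unit vector $v$, supported in
$P$, with $1-|r\bar v|^2=\|A\|$, and put
$$
a_i=\sum_x\varphi_i(x)|(S\bar v)(x)|^2 .
$$
The squared norm of $S\bar v$ on the spent nodes is $o(1)$. So is its squared norm on
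$\{|B|>\rho_t+s\}$, by Lemma \ref{l:local}(c). We can therefore choose the class so that
\begin{equation}\label{e:class}
\|A\|\lesssim\sum_ia_i+o(1),
\end{equation}
where $i$ now runs over that class.

\smallskip\noindent\textbf{3. The fluctuation produced by one block.}
Consider the run which spends block $i$ alone, under $\DP$. Let $M_i$ be the martingale
$v^*r\bar v$ minus its initial value, and let $M_i^*$ be the maximum of $|M_i|$. Put
$$
\nu_i=\DE|M_i(\mathrm{end})|^2,\qquad\lambda_i=\sup_{b>0}b\,\DP\{M_i^*\ge b\}.
$$
Integrating the bound $\DP\{M_i^*\ge b\}\le\min(\lambda_i/b,\nu_i/b^2)$, we find
\begin{equation}\label{e:interp}
\DE(M_i^*)^{4/3}\lesssim\lambda_i^{2/3}\nu_i^{1/3}.
\end{equation}

By \eqref{e:energy},
$$
\cE(vv^*+\varphi_i)-\cE(vv^*)-\cE(\varphi_i)=-4\sum_x\varphi_i(x)|(S\bar v)(x)|^2 .
$$
The last sum starts at $a_i$ and never exceeds $1$. If there is no alarm, it ends below $\delta$.
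Polarizing Proposition \ref{p:dirichlet}(b), we get
$$
a_i\le\DE\sqrt{q(vv^*)\,q(\varphi_i)}+o(1).
$$
Apply H\"older's inequality with exponents $4/3$ and $4$. By Proposition \ref{p:dirichlet}(d),
$\DE\,q(\varphi_i)^2\lesssim E_i^2$. For the other factor, use Proposition \ref{p:dirichlet}(c) and
Burkholder's inequality $\DE(\sum|dM|^2)^{2/3}\lesssim\DE(M^*)^{4/3}$ \cite{Bk}. With
\eqref{e:interp}, this gives $a_i\lesssim\lambda_i^{1/2}\nu_i^{1/4}E_i^{1/2}+o(1)$. Summing and
using \eqref{e:class},
\begin{equation}\label{e:A}
\|A\|\lesssim\Big(\sum_i\lambda_i\Big)^{1/2}\Big(\sum_i\nu_i\Big)^{1/4}
\Big(\sum_iE_i^2\Big)^{1/4}+o(1).
\end{equation}

\smallskip\noindent\textbf{4. Making the blocks act coherently.}
The increments of $M_i$ are at most $C\kappa$, by \eqref{e:dS}. Stop $M_i$ when it first reaches
modulus $b$, and divide by $b+C\kappa$. For a suitable $b$ we obtain a variable $\xi_i$, depending
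only on block $i$, with
$$
|\xi_i|\le1,\qquad\DE[M_i(\mathrm{end})\,\bar\xi_i]\ge\lambda_i/2-C\kappa .
$$
Let $F$ be the constant $1$, or the value after part (ii) of an entry of $S$ away from the blocks.
With the other blocks fixed, $\DE[F\xi_i]=0$. Indeed, in each step the increments of both
martingales are holomorphic in $\zeta$ and vanish at $\zeta=0$, so their product has mean zero.

For $|z|=1$, consider the Riesz product $\varrho_z=\prod_i(1+\Re(z\bar\xi_i))$. It is a probability
density bounded by $2^{CN}$. In $\DE[F\varrho_z]$, all terms containing an unconjugated $\xi_i$
vanish. So this mean is a polynomial in $z$:
\begin{equation}\label{e:riesz}
\DE[F\varrho_z]=F_0+\frac z2\sum_i\DE[F\bar\xi_i]+z^2(\cdots),
\end{equation}
where $F_0$ is the value before part (ii).

Let $\varrho$ be the average of $\varrho_z$ over the circle. In part (ii) we use the density
$(1+\varrho)/2$. By \eqref{e:riesz}, it preserves the martingale property. The mean decrease of
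$\Tr A$ is the mean increase of $\|r\|_2^2$. Under $\DP$ it is at least $\sum\nu_i$, as the blocks are
independent. Under $\varrho$ it is at least $\frac14|\sum_i\DE[M_i(\mathrm{end})\bar\xi_i]|^2$, by
Jensen's inequality and Parseval's identity in \eqref{e:riesz}. Hence the conditional mean decrease
$g_t$ of $\Tr A$ in part (ii) satisfies
$$
\sum_i\nu_i+\Big(\sum_i\lambda_i\Big)^2\lesssim g_t+o(1),
$$
and \eqref{e:A} becomes
\begin{equation}\label{e:A2}
\|A\|\lesssim g_t^{1/2}\Big(\sum_iE_i^2\Big)^{1/4}+o(1).
\end{equation}

\smallskip\noindent\textbf{5. Conclusion.}
The conditional mean of $\sum_tg_t$ is at most the value of $\Tr A$ after Step 1, which is tight.
Together with \eqref{e:Ei}, this shows that with $\DQ$-probability at least $0.9$ there is a stage
with $g_t\lesssim1/N$ and $\sum_iE_i^2\lesssim N$. At that stage
$\|A\|\lesssim N^{-1/4}+o(1)$, by \eqref{e:A2}.

Choose $N$ large in terms of $m$ and $\tau$. By \eqref{e:tail}, $\Tr A$ drops below $\tau/4$ at some
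time, with probability at least $3/4$. By optional stopping, it then ends below $\tau$ with
conditional probability at least $3/4$. Hence $\DP\{\Phi\le\tau\}\ge2^{-CN^2-1}$.
\end{proof}

\section{Scale induction for the conductance}\label{s:induction}

A box is \emph{finished} if it is ordinary and closed, or if it is a node which has been spent and
then subjected to one Cauchy move. When all boxes are finished, the potential is real; we denote it
by $V+W$. All the random variables are attached to boxes and are independent, and the restriction of
$W$ to a box depends only on those within distance $100$. By \eqref{e:size}, for each box $B$,
\begin{equation}\label{e:overflow}
\DP\{\max_B|W|>\eps\}\le C(\kappa)/R .
\end{equation}

For a set $X$ of boxes, let $X^+$ consist of $X$ and the nodes within distance $16$ of it. All boxes
outside $X^+$ can be finished while $X^+$ stays open.

Partition the lattice of boxes into \emph{$L$-squares}, of side $L$. For an $L$-square $U$, let
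$U_j$ be the $j\times j$ block of $L$-squares centered at $U$. Let $X$ be the first layer outside
$U_7$. On $\Lam=U_7\cup X$, keep $U^+$ and $X^+$ open, finish all other boxes, and put
$$
g(U)=\cc(U^+,X^+).
$$

\begin{prop}\label{p:small}
For each $\gamma\in(0,1/2)$ there are $L\ge1000$ and $\kappa$ such that
$\DE\,g(U)^{1/4}\lesssim\gamma^{1/4}$ for all $V$, all $U$ and all $R\ge R_0$.
\end{prop}

\begin{proof}
Take $p$ from Proposition \ref{p:ring} with $\tau=\gamma^2$, and put
$k=\lceil25p^{-1}\log(1/\gamma)\rceil$. Choose a large $n$, then a much larger odd $\rho_0$, and set
$L=5^k\rho_0$. Finally take $\delta$ and $\kappa$ small. Here $o(1)$ denotes numbers which these
choices make as small as we like.

Keep $U$ and $X$ open and let the rest be fresh. Let the test function $h^0$ pass linearly from $1$
on $U_3$ to $0$ outside $U_5$.

\smallskip\noindent\textbf{1. The order of elimination.}
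The $16$ $L$-squares of $U_5\setminus U_3$ are said to have level $k$. A square $Q$ of level $j\ge1$
splits into $25$ squares of level $j-1$ and side $\rho=5^{j-1}\rho_0$. One of them is its
\emph{center}, the next $8$ form its \emph{belt}, and the outer $16$ form its \emph{frame}. The belt
contains a ring of scale $\rho$.

Call $Q$ \emph{insulating} if this ring has $\Phi\le\tau$ and an independent coin attached to $Q$
shows heads. By Proposition \ref{p:ring}, we can bias the coin so that this has probability exactly
$p$. The event depends only on the coin and on variables attached to the belt.

We process the squares of level $k$ in turn. To process a square of level $0$, spend its nodes. To
process a square $Q$ of higher level:
\begin{enumerate}[(i)]
\item process the squares of its belt;
\item if $Q$ is insulating, replace the current test function on the center of $Q$ by its value at
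the central box;
\item process the center and the squares of the frame.
\end{enumerate}
The nodes are spent in a single run. We stop the whole procedure at its alarm. By
Proposition \ref{p:dirichlet}(b), the mean energy of the current test function increases by at most
$O(\delta)$ in total, apart from the operations (ii).

\smallskip\noindent\textbf{2. The cost of the operations \textup{(ii)}.}
At the time of (ii), the center and the frame of $Q$ are fresh. The operation removes all terms of
the energy with both boxes in the center. It may increase the terms with exactly one box there. The
other box is then a spent node, or lies in the frame, or lies outside $Q$. The oscillation of the
test function on $Q$ is $O(\rho/L)$. So the increase is at most a constant times
$$
\delta+(\rho/L)^2\,\cc(\text{center},\text{frame})+\cc(\text{center},Q^c).
$$
The last term has mean $\lesssim\rho e^{-c\rho}$, by Lemma \ref{l:local}(c).

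For the middle term, consider the state which agrees with the ring of $Q$ and is open everywhere
else in $\Lam$. With $|B|$ measured from the central box of $Q$, let $P=\{|B|<0.7\rho\}$. Two
applications of Lemma \ref{l:screen} give $\cc(P,P^c)\le16\Phi$ in this state. The state at the time
of (ii) is obtained from it by moves, each supported in $P$ or in $P^c$. By Lemma \ref{l:mart}(b),
$$
\DE\big[\cc(\text{center},\text{frame});\ Q\text{ is insulating}\big]\le16p\tau .
$$
Each level has $O(L^2/\rho^2)$ squares. The total mean cost is therefore
$\lesssim kp\tau+o(1)\lesssim\gamma$.

\smallskip\noindent\textbf{3. The gain.}
Call a pair $(B,B')$ \emph{short} if $0<\dist(B,B')\le n$ and $B$ lies in a square of level $0$, at
distance greater than $n+200$ from its complement. By Lemma \ref{l:local}(a,c), the other pairs
contribute $O(e^{-cn}+n/\rho_0)=o(1)$ to the initial mean energy. By Lemma \ref{l:local}(b), at a
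total mean cost $o(1)$ we may replace $\cc(B,B')$ by $\cc^{(n)}(B,B')$ in all short pairs. This holds
simultaneously for all times before their square of level $0$ is processed.

Call a short pair \emph{protected} if it lies in the center of some insulating square. Until
operation (ii) of the largest such square, its own square of level $0$ is untouched, and the test
function equals $h^0$ there. At that operation its term is removed. If the alarm comes first, its
term is still present in the energy at the alarm.

Write $\cE_{\rm end}$ for the final energy. In every case, the energy when the procedure stops, plus
all removed terms, is at least $\cE_{\rm end}\one_{\{\text{no alarm}\}}$ plus the terms of all
protected pairs. Comparing with the initial energy, we obtain from Steps 1 and 2
$$
\DE[\cE_{\rm end};\text{no alarm}]\le
\sum_{\rm short}\DE\big[\cc^{(n)}(B,B');\text{not protected}\big](h^0_B-h^0_{B'})^2+C\gamma .
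$$

Let $j(B)$ be the number of levels at which $B$ lies in a center. The corresponding belts are
disjoint from each other and from the square of level $0$ containing $B$. So the pair is unprotected
with probability $(1-p)^{j(B)}$, independently of $\cc^{(n)}(B,B')$. By Lemma \ref{l:local}(a), the
last sum is
$$
\lesssim L^{-2}\sum_{B\subset U_5\setminus U_3}(1-p)^{j(B)}=16(1-p/25)^k\le16\gamma .
$$

\smallskip\noindent\textbf{4. Conclusion.}
If there is no alarm, then at the end $\cc(U_3,U_3^c)\le\cE_{\rm end}+\delta$. By
Lemma \ref{l:mart}(b), this conductance is a supermartingale during the run and during the remaining
moves, and its final value is $g(U)$. Thus $\DE[g(U);\text{no alarm}]\lesssim\gamma$. Its initial
mean is $\lesssim L$ by Lemma \ref{l:local}(a,c), so $\DE\,g(U)\lesssim L$. H\"older's inequality
gives $\DE\,g(U)^{1/4}\lesssim\gamma^{1/4}+L^{1/4}\delta^{3/4}$, and we take $\delta$ small.
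\end{proof}

\section{Decay of the Green functions. Proof of Theorem \ref{t:gap}}\label{s:gap}

\subsection{Fractional moments}

The next argument is a scale invariant form of the finite-volume criteria of \cite{ASFH,AENSS}.

\begin{lemma}\label{l:fm}
There are $L$ and $\kappa$, depending only on $\eps$, such that the following holds for all
$R\ge R_0$. Let $\Lam$ be a square made of $L$-squares, and let $G=(\Delta_\Lam+V+W)^{-1}$. Then
$\DE|G(x,y)|^{1/2}\lesssim R^{1/2}$ for all $x,y\in\Lam$. If $y$ is a boundary site of $\Lam$, then
$$
\DE|G(x,y)|^{1/2}\lesssim R\,e^{-c\dist(x,\Lam^c)/(LR)},
$$
where the distance is measured in lattice sites.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{e:res2} and \eqref{e:weak} with $X=\Lam$, since
$\|G^0\|\le1/\eta$.

Let $Y$ be the box of $y$, and let $U$ be an $L$-square with $U_{21}\subset\Lam$. Keep $U^+$ and
$Y^+$ open, finish all other boxes, and put $F(U)=\DE\,\cc(U^+,Y^+)^{1/4}$. We use the same
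definition for the $L$-squares in $U_9$. By unitarity, $F\le|Y^+|^{1/4}\lesssim R^{1/2}$.

Let $\Sigma=U_9\setminus U_7$, and finish $\Sigma^+$ last. By \eqref{e:factor}, \eqref{e:res1} and
\eqref{e:weak},
$$
F(U)\lesssim\DE\big[\cc(U^+,\Sigma^+)^{1/4}\,\cc(\Sigma^+,Y^+)^{1/4}\big],
$$
where $\Sigma^+$ is open on the right. By Lemma \ref{l:screen}, $\cc(U^+,\Sigma^+)\le4g(U)$.

Let $\cc'$ refer to the state in which all of $U_9^+$ is open. Let $\cc''$ refer to the same state
with $U_9$, except for its outermost layer, deleted from the domain. Lemma \ref{l:screen} also gives
$$
\cc(\Sigma^+,Y^+)\le4\cc''(\Sigma^+,Y^+)\le16\cc'(\Sigma^+,Y^+).
$$
The middle term is independent of $g(U)$. Now $\Sigma^+$ is covered by $32$ sets $U'^+$, with
$U'\subset\Sigma$, and $\DE\,\cc'(U'^+,Y^+)^{1/4}\le F(U')$ by Lemma \ref{l:mart}(a). Therefore
$$
F(U)\le C\,\DE\,g(U)^{1/4}\,\max_{U'\subset\Sigma}F(U').
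$$

The constant does not depend on $L$ or $\kappa$. Choose them by Proposition \ref{p:small} so that the
factor before the maximum is at most $1/2$. Iteration gives
$F(U)\lesssim R^{1/2}e^{-c\dist(x,\Lam^c)/(LR)}$ for $x\in U$. Finally, finish $U^+$ and then $Y^+$,
using \eqref{e:res2} and \eqref{e:weak} each time. We obtain
$\DE|G(x,y)|^{1/2}\lesssim\eta^{-1/2}F(U)$. If $U_{21}\not\subset\Lam$, the first bound suffices.
\end{proof}

\subsection{Selection of the perturbation}

We use the Lov\'asz Local Lemma \cite{EL} in the following form. Suppose that finitely many events
have probability at most $p$, that each is independent of the family of all the others except at
most $d\ge1$ of them, and that $4pd\le1$. Then with positive probability none of them occurs.

\begin{proof}[Proof of Theorem \ref{t:gap}]
Fix $L$ and $\kappa$ as in Lemma \ref{l:fm}. Partition $\DZ^2$ into square cells $C_i$ of side
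$\lceil\log^2R\rceil LR$. Let $\Lam_i$ be the $3\times3$ block of cells centered at $C_i$, let
$\partial\Lam_i$ be its inner boundary, and put $G_i=(\Delta_{\Lam_i}+V+W)^{-1}$. Call $i$
\emph{good} if
$$
\max_{\Lam_i}|W|\le\eps,\qquad\|G_i\|\le R^{20},\qquad
\|\one_{\partial\Lam_i}G_i\one_{C_i}\|\le10^{-2}.
$$
By \eqref{e:overflow}, Lemma \ref{l:fm} and Markov's inequality, the probability that $i$ is good
tends to $1$ as $R\to\infty$, uniformly in $i$ and $V$. This event depends only on the variables in
the $5\times5$ block of cells about $C_i$.

Fix a large $R=R(\eps)$. By the Local Lemma with $d=80$, for each finite set of indices there is a
$W$ for which all of them are good. The three conditions are closed under pointwise convergence. A
diagonal argument gives a real $W$ with $\|W\|_\infty\le\eps$ for which every $i$ is good.

The operator $\mathcal P=\sum_iG_i\one_{C_i}$ has norm at most $3R^{20}$. We have
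$H_{V+W}\mathcal P=1+\sum_iK_i$, where $K_i=K_i\one_{C_i}$ has norm at most $4\cdot10^{-2}$ and its
range is supported on the outer boundary of $\Lam_i$. Each site lies in at most $25$ of these
boundaries, so $\|\sum_iK_i\|\le1/5$. Thus the self-adjoint operator $H_{V+W}$ has a right inverse of
norm at most $4R^{20}$. The theorem follows with $\delta_\eps=R^{-20}/4$.
\end{proof}

\section{Generic spectral type. Proof of Theorem \ref{t:generic}}\label{s:generic}

Let $\mu_{V,x}$ be the spectral measure of $H_V$ and the vector $\one_x$. We use two classical
results. By the Combes--Thomas estimate \cite{CT}, the resolvent kernel decays exponentially at
energies outside the spectrum, and eigenfunctions decay exponentially at energies outside the
essential spectrum. By the Simon--Wolff theorem \cite{SW}, if
$\int(t-E)^{-2}d\mu_{V,x}(t)<\infty$ for a.e.\ $E$, then $\mu_{V+\lambda\one_x,x}$ is pure point for
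a.e.\ $\lambda$.

\subsection{Density of point spectrum}

We surround $x$ by a sequence of barriers, in the manner of Simon and Spencer \cite{SS}.

\begin{lemma}\label{l:dense}
For each $x$, the potentials $V$ for which $\mu_{V,x}$ is pure point are dense.
\end{lemma}

\begin{proof}
Fix $V$ and $\eps\in(0,1)$. By Theorem \ref{t:gap}, there are $W_1,\dots,W_J$ of norm at most $\eps$
such that each $E$ with $|E|\le\|V\|_\infty+5$ lies outside $\sigma(H_{V+W_j})$ for some $j$.
Let $Q(n)$ be the square of radius $n$ about $x$, and let $Q_n=Q(n^2)$. Put $W=W_j$ on
$Q_{n+1}\setminus Q_n$ when $n\equiv j\pmod J$, and $W(x)=0$. Write $H=H_{V+W}$.

The restriction $H_{Q_n}$ has $O(n^4)$ eigenvalues. By the Borel--Cantelli lemma, for a.e.\ $E$ we
have $\|(H_{Q_n}-E)^{-1}\|\le n^6$ for all large $n$. Fix such an $E$ in the above range, and a
corresponding $j$. For large $n\equiv j$, put
$$
u_n=(H_{Q_{n+1}}-E)^{-1}\one_x,\qquad v_n=\one_{Q(n^2+n)}u_n .
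$$
In the interior of $Q_{n+1}\setminus Q_n$ we have $(H_{V+W_j}-E)u_n=0$. By the Combes--Thomas
estimate for $H_{V+W_j}$, $u_n$ is exponentially small in the middle of this annulus. Hence
$(H-E)v_n=\one_x+O(e^{-cn})$ in $\ell^2$.

The difference $v_{n+J}-v_n$ is supported in $Q_{n+J+1}$, so its norm is $O(n^6e^{-cn})$. Thus $v_n$
converges to a solution $v\in\ell^2$ of $(H-E)v=\one_x$, and
$\int(t-E)^{-2}d\mu_{V+W,x}(t)<\infty$. Energies outside the above range are not in $\sigma(H)$. The
Simon--Wolff theorem completes the proof.
\end{proof}

\subsection{The category argument}

As in \cite{AD}, we obtain pure point spectrum by showing that the essential spectrum has no weight.
Recall that $\sigma(H_V)$ and $\sigma_\ess(H_V)$ are $1$-Lipschitz functions of $V$ in the Hausdorff
metric.

\begin{proof}[Proof of Theorem \ref{t:generic}]
(A) By Theorem \ref{t:gap}, the open set $\mathcal U_E=\{V:E\notin\sigma(H_V)\}$ is dense for each
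$E$. On the intersection of these sets over rational $E$, the spectrum is nowhere dense.

To exclude isolated points, let $I\subset I'$ be intervals with rational endpoints, $I$ closed and
$I'$ open. Consider the potentials for which $\sigma_\ess(H_V)$ either misses $I$ or has at least two
points in $I'$. They form an open set, which is also dense. Indeed, if $E\in\sigma_\ess(H_V)\cap I$,
take a Weyl sequence at $E$ with finite, disjoint supports, and add a small constant $t$ to $V$ on
the support of every second term. Then both $E$ and $E+t$ lie in the essential spectrum. Intersecting
over $I$ and $I'$, we see that generically $\sigma_\ess(H_V)$ has no isolated points.

(B) The set $\mathcal O_{x,k}=\{V:\mu_{V,x}(\sigma_\ess(H_V))<1/k\}$ is open, by the continuity of
the essential spectrum and the weak continuity of $\mu_{V,x}$. We show that it is dense. By
Lemma \ref{l:dense}, it suffices to approximate a potential $V$ for which $\mu_{V,x}$ is pure point.

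Choose a finite set $F$ with $\mu_{V,x}(F)>1-1/k$. Since $\bigcap_{E\in F}\mathcal U_E$ is dense,
there is an arbitrarily small $W$ such that $\sigma(H_{V+W})$ misses an open set $O\supset F$. Put
$V_n=V+W\one_{Q(n)^c}$. Then $\sigma_\ess(H_{V_n})=\sigma_\ess(H_{V+W})$ misses $O$. On the other
hand, $H_{V_n}\to H_V$ strongly, so
$$
\liminf_n\mu_{V_n,x}(O)\ge\mu_{V,x}(O)>1-1/k .
$$
Thus $V_n\in\mathcal O_{x,k}$ for large $n$. Assertion (B) holds on $\bigcap_{x,k}\mathcal O_{x,k}$.

(C) By (B), the spectral projection of $\sigma_\ess(H_V)$ is zero. So all eigenvalues belong to the
discrete spectrum, and the eigenfunctions are complete. They decay exponentially by the
Combes--Thomas estimate.
\end{proof}

\end{document}
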